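# Hofer-stability of topological entropy for Hamiltonian diffeomorphisms in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the topological entropy of Hamiltonian diffeomorphisms under Hofer-small perturbations, in dimension at least four. On a closed symplectic manifold with rational symplectic class, we prove that a $C^1$-generic Hamiltonian diffeomorphism without dominated splitting is a lower semi-continuity point of the entropy for Hofer's metric. In particular, this holds for a $C^1$-generic Hamiltonian diffeomorphism of $\mathbb{CP}^n$. The main ingredient is a higher-dimensional substitute for braid stability.

## 1. Introduction

This article asks whether the entropy of a Hamiltonian system survives perturbations that are small only in energy. Alves and Meiwes [AM] proved that it does for Hamiltonian diffeomorphisms of surfaces. Alves, Dahinden, Meiwes and Pirnapasov [ADMP] proved the analogue for generic Reeb flows in dimension three. Both proofs use the linking of periodic orbits, which is unavailable in higher dimensions. Theorem 1 below shows that the phenomenon nevertheless occurs in every dimension. We begin with the notions needed to state it.

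### 1.1. Preliminary notions

**The space of Hamiltonian diffeomorphisms.** Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n\ge4$. We assume that it is *rational*: the periods of $\omega$ lie in $\ell\mathbb Z$ for some $\ell>0$. Smooth projective varieties are examples. We write $\mathrm{Ham}(M)$ for the group of smooth Hamiltonian diffeomorphisms, and $\mathrm{Ham}^1(M)$ for its closure among $C^1$-diffeomorphisms. "Generic" refers to a dense $G_\delta$ set in the $C^1$-topology.

**The Hofer distance.** The distance $d_H(\varphi,\psi)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians generating $\psi\varphi^{-1}$. It gives no control on the vector field of $H$. Since the flux group is discrete, $C^1$-small elements of $\mathrm{Ham}(M)$ are Hofer-small. Hence $d_H$ extends continuously to $\mathrm{Ham}^1(M)$.

**Dominated splittings.** A non-trivial continuous invariant splitting $TM=E\oplus F$ is *dominated* if, for some $k$, we have $2|D\varphi^ku|\le|D\varphi^kv|$ for all unit vectors $u\in E_x$, $v\in F_x$. A symplectomorphism has such a splitting exactly when it is partially hyperbolic or Anosov [BV]. Let $\mathcal E(M)\subset\mathrm{Ham}^1(M)$ be the interior of the set of maps without one. It contains a neighbourhood of the identity.

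**The topological entropy.** We write $h_{\rm top}$ for the topological entropy. For $\varphi\in\mathrm{Ham}^1(M)$ put
$$\underline h(\varphi)=\lim_{\delta\to0}\ \inf\{h_{\rm top}(\psi)\mid\psi\in\mathrm{Ham}(M),\ d_H(\varphi,\psi)<\delta\}.$$
This is the part of the entropy that survives all sufficiently Hofer-small smooth perturbations.

### 1.2. Main results

**Theorem 1.** *A generic $\varphi\in\mathcal E(M)$ satisfies $\underline h(\varphi)=h_{\rm top}(\varphi)>0$. In particular, for every $\epsilon>0$ there is $\delta>0$ such that*
$$h_{\rm top}(\psi)>h_{\rm top}(\varphi)-\epsilon\qquad\text{for all }\psi\in\mathrm{Ham}(M)\text{ with }d_H(\varphi,\psi)<\delta.$$

The following consequence involves only smooth maps.

**Corollary 1.** *For every $\epsilon>0$, a $C^1$-open and dense set of maps $\varphi\in\mathcal E(M)\cap\mathrm{Ham}(M)$ satisfies $\underline h(\varphi)>\max\{0,h_{\rm top}(\varphi)-\epsilon\}$.*

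On some manifolds the assumption on splittings is automatic.

**Corollary 2.** *Let $M$ be $\mathbb{CP}^n$, or a four-manifold as above with non-zero Euler characteristic. Then Theorem 1 and Corollary 1 hold with $\mathrm{Ham}^1(M)$ in place of $\mathcal E(M)$.*

**Significance of the results.** According to [ADMP], this line of research began with Polterovich's question whether $h_{\rm top}$ is lower semi-continuous for Hofer's metric. To our knowledge, Theorem 1 is the first generic positive answer beyond surfaces.

The usual Floer-theoretic estimates compare $\varphi^k$ and $\psi^k$ with an error $k\delta$. On $\mathbb{CP}^n$, where finite bars have bounded length, they say nothing about these bars once $k\gg1/\delta$. Our estimates are uniform in $k$. They also recover the whole entropy, and not just its positivity.

### 1.3. Strategy of the proof

As in [AM, ADMP], we approximate the entropy by a topological lower bound and prove that this bound is stable. In place of a braid we use a domain $\Omega$ bounded by a *wall* of fixed points. The lower bound is the growth rate of intersection numbers of two Lagrangians $L,L'$ in a double cover of $\Omega$. Its stability, Theorem 3.2, has three ingredients.

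1. The pair $(\psi^kL,\psi^{k+1}L)$ is symplectomorphic to $(L,\psi L)$. An essential crossing of the wall would be visible in the barcode of this pair. So $\psi^kL$ avoids the wall up to an error $O(\delta)$, for all $k$.
2. We keep track of an algebraic lift of $\psi^kL$ to the cover. Over $\mathbb F_2$, the local system of a double cover is an extension of trivial ones. This lets us reduce the error of the lift to $O(\delta)$ after every step.
3. Such lifts have an integer intersection number, which cannot change in a small step.

We then show that $C^1$-small perturbations create walls whose growth rate almost attains the upper bound in Ruelle's inequality.

### 1.4. Context

Further stability results on surfaces appear in [CM, H, AMS, Gr]. In arbitrary dimension, Dahinden [D] obtained stable entropy bounds from the growth of Floer homology, and Çineli, Ginzburg and Gürel [CGG] related entropy to barcodes. Meiwes [Me] proved stability of volume growth when the Lagrangian is perturbed and the map is kept fixed.

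Several ideas used below come from elsewhere. Our model imitates Thurston's multi-twist construction and the Burau estimate for braids. Its insertion follows Newhouse's horseshoe construction, in the sharp form due to Buzzi, Crovisier and Fisher [BCF]. Working with sheaves modulo a small energy goes back to Tamarkin [T] and Guillermou [Gu]. Our lifts resemble the equivariant structures of Seidel and Solomon [SS], and our index is a quantitative Whitehead torsion. The presentation of $M$ as a reduction of Euclidean space is in the spirit of [GT].

### 1.5. Future directions

We do not treat $C^\infty$-generic maps, partially hyperbolic maps, or irrational symplectic classes. Nor do we treat Reeb flows in dimension at least five. For these one must also count the turns around a closed orbit, which requires an infinite cyclic cover. The second ingredient above does not apply to such covers.

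**Plan of the paper.** Section 2 collects the sheaf theory. Section 3 states the stability result and deduces Theorem 1 from it. Section 4 proves the stability result, and Section 5 proves Corollary 2.

## 2. Preliminaries

In Sections 2 and 4, the letter $C$ denotes absolute constants.

### 2.1. The Tamarkin category

We use the microlocal theory of [KS], also for unbounded complexes [RS]. Let $\mathbb F=\mathbb F_2$, let $*$ be convolution in a real variable $t$, and put $\mathbf 1=\mathbb F_{\{t\ge0\}}$. The category $\mathcal T(X)$ consists of the complexes of sheaves $F$ on $X\times\mathbb R$ with $F*\mathbf 1\cong F$.

The variant $\mathcal T_\ell(X)$ uses $X\times\mathbb R/\ell\mathbb Z$ and the coefficients $\mathbb F[u^{\pm1}]$, with $\deg u=2$. Kernels from $\mathcal T$ act on it. We write composition of kernels as juxtaposition.

The part of the microsupport with positive $dt$-component defines a set $ss(F)$ in $T^*X\times\mathbb R$, or in $T^*X\times\mathbb R/\ell\mathbb Z$. It is normalized so that $ss(\mathbb F_{\{t\ge f\}})$ is the $1$-jet of $f$. Its projection to $T^*X$ is denoted by $|F|$.

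An object over $\mathbb R^N$ is *tame* if it has compact support and every non-zero covector in its microsupport has positive $dt$-component. A tame object with $|F|=\emptyset$ vanishes. A *quantization* of a closed connected oriented immersed Lagrangian is a tame object whose set $ss$ is an embedded Legendrian lift, along which it is simple.

Translation in $t$ gives functors $T_a$ and, for $a\ge0$, morphisms $\tau_a:F\to T_aF$. A morphism $F\to T_aF'$ has *loss* $a$, and composing with $\tau$ *raises* the loss. An object is *$a$-torsion* if its $\tau_a$ vanishes. Two objects are *$a$-close* if there are morphisms of loss $a$ in both directions whose composites are $\tau_{2a}$. Finally, put
$$B_a=\mathbb F_{[-a,0)}[1]=\mathrm{Cone}(T_{-a}\mathbf 1\to\mathbf 1).$$
This is the Koszul algebra of $\tau_a$.

We use the following standard facts.

**(S1)** [GKS, AI] Every $\theta\in\mathrm{Ham}_c(\mathbb R^{2N})$ has an invertible kernel $K_\theta$, with $K_{\theta\theta'}\cong K_\theta K_{\theta'}$. It preserves tameness and simplicity, and moves $ss$ by the contact lift of $\theta$. If $\theta$ has a Hamiltonian bounded by $\delta$, then $K_\theta$ is $C\delta$-close to the identity kernel. Quantizations also extend along Legendrian isotopies.

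A tame object can be displaced from its own support, so it is $a$-torsion for some $a$.

**(S2)** (Microlocal Morse lemma; see [Gu].) Let $F,F'$ be tame, and suppose that $ss(F)\cap T_css(F')=\emptyset$ for all $c\in(a,b]$. Then $\mathrm{Hom}^*(F,T_aF')\to\mathrm{Hom}^*(F,T_bF')$ is bijective.

**(S3)** [KS, §7.5], [I] Regard a tame $G\in\mathcal T(\mathbb R^N)$ as a kernel with values over a point, reversing the sign of its covectors in $|G|$. For tame $F\in\mathcal T_\ell(\mathbb R^N)$, the object $GF\in\mathcal T_\ell(\mathrm{pt})$ vanishes if $|G|\cap|F|=\emptyset$. If $G$ and $F$ quantize transverse Lagrangians, the microstalks of $GF$ consist of one line for each intersection point, placed at its action. Up to a global sign, the parity of this line is the sign of the intersection.

In the transverse case $GF$ is a finite sum of interval sheaves. It is therefore a finite iterated cone of images of sheaves $\mathbb F_{\{t\ge a\}}$. Morphisms between these images are power series, with $\tau_a$ corresponding to $T^a$.

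Thus $GF$ gives a $\mathbb Z/2$-graded free complex over the Novikov ring $\Lambda_0$ of $\mathbb F$, with one generator for each intersection point. Morphisms give chain maps up to homotopy. A morphism $GF\to GF*B_a$ gives a chain map modulo $T^a$, and composing such morphisms by the product of $B_a$ corresponds to multiplying matrices.

### 2.2. Symbols

Write $\int$ for the direct image with proper supports. For $\sigma\in\mathcal T(\mathbb R^{2N})$ define the kernel
$$\mathrm{Op}(\sigma)(x,y)=\int T_{(x-y)\cdot p}\,\sigma(x,p)\,dp\ [N].$$
Then $\mathrm{Op}(\mathbf 1)$ is the identity kernel. Base change gives $\mathrm{Op}(\sigma)\mathrm{Op}(\sigma')\cong\mathrm{Op}(\sigma\#\sigma')$, where
$$(\sigma\#\sigma')(x,p)=\int T_{(x-y)\cdot(p'-p)}\,\sigma(x,p')*\sigma'(y,p)\,dy\,dp'\ [N].\tag{2.1}$$

We call $\sigma$ a *symbol* if its support is bounded in $t$ and, on its microsupport, the $(dx,dp)$-component is bounded by a multiple of the $dt$-component. A point $(x,p;\xi,\eta;t)\in ss(\sigma)$ has *input* $(x+\eta,p)$ and *output* $(x,p+\xi)$.

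**Lemma 2.1.** *If $\sigma$ is a symbol and $F$ is tame, then $\mathrm{Op}(\sigma)F$ is tame. Each point of $|\mathrm{Op}(\sigma)F|$ is the output of a point of $ss(\sigma)$ with input in $|F|$. The same holds for $G\,\mathrm{Op}(\sigma)$, with inputs and outputs exchanged.*

*Proof.* The integral $\int T_{-y\cdot p}F(y)\,dy$ is proper. It has empty $ss$ for large $p$, so it vanishes there. The remaining integral in $p$ is therefore proper too, and all tensor products involved are non-characteristic. The claim follows from the estimates of [KS, §5.4]. For $G$, integrate first in $x$. ∎

### 2.3. Cut-off kernels

Let $h\ge0$ be a smooth function on $\mathbb R^{2N}$ that is constant at infinity, and let $\mathcal L$ be a local system near its support. Put
$$Q_h(\mathcal L)=\mathrm{Op}\big(\mathcal L\otimes\mathbb F_{\{-h\le t<0\}}[1]\big),\qquad Q_h=Q_h(\mathbb F).$$
For constant $h=a$, the kernel $Q_a$ is convolution with $B_a$. For $h'\le h$ there is a restriction morphism $r:Q_h(\mathcal L)\to Q_{h'}(\mathcal L)$. Its cone has a symbol whose inputs and outputs lie within $\sup(|dh|+|dh'|)$ of $\mathrm{supp}(h-h')$.

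**Lemma 2.2.** *Let $h'\le h\le a$, with $h=a$ near the closed $\sqrt a$-neighbourhood of $\mathrm{supp}\,h'$. There is a morphism*
$$\mu:Q_h(\mathcal L)Q_h(\mathcal L')\to Q_{h'}(\mathcal L\otimes\mathcal L').$$
*It is natural in the local systems and commutes with restrictions, including those that decrease $a$. For $h=h'=a$ and trivial coefficients, it is the product of $B_a$.*

*Proof.* Restrict the integral (2.1) to the closed subspace $y-x=p'-p=v$, on which the phase is $-|v|^2$. Then restrict the result to $\mathrm{supp}\,h'\times[-a,\infty)$. Both factors are supported in $t\le0$, so only points with $|v|^2\le a$ contribute. At these points $h=a$, and the local systems are canonically identified with their stalks at $(x,p)$.

We have $\int\mathbb F_{\{t\ge-|v|^2\}}\,dv\,[N]=\mathbf 1$, and the restriction of $B_a*B_a$ to $[-a,\infty)$ is $B_a$. So the result is $(\mathcal L\otimes\mathcal L')_{\mathrm{supp}\,h'}\boxtimes B_a$. Restricting further to $t\ge-h'$ defines $\mu$.

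All these maps are restrictions, which gives the compatibilities. For constant symbols the first restriction is an isomorphism, because the subspace is maximal negative definite for the phase. This gives the last assertion. ∎

## 3. The stability result and the proof of Theorem 1

### 3.1. Walls and the stability result

**Definition 3.1.** A *wall* of a symplectomorphism $\varphi$ is a compact connected set $Z$ with the following property. Near $Z$, the map $\varphi$ is the time-one map of an autonomous Hamiltonian that vanishes to infinite order on $Z$ and has a constant non-zero sign off $Z$.

Let $Z$ be a wall and $L$ a closed immersed Lagrangian with periods in $\ell\mathbb Z$, both in Euclidean space. Lift $\varphi$ to the strict contactomorphism of $\mathbb R^{2n}\times\mathbb R/\ell\mathbb Z$ that is the identity over $Z$. We call $L$ *non-resonant* if its Legendrian lift is disjoint from its image under this map.

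The *standard Whitney sphere* is the immersed Lagrangian with front $t=\pm(4-|x|^2)^{3/2}$. It has one double point. It is quantized by the constant sheaf on the half-open region between the two sheets of the front. A *Whitney sphere* is an image of it under a homothety and a Hamiltonian diffeomorphism.

Suppose that a double cover of an open subset of Euclidean space is trivial over the images of $L$ and $L'$. We write $I(L,L')$ for the intersection number of lifts of $L$ and $L'$. Their ordinary intersection number vanishes, so changing a lift changes only the sign of $I$.

**Theorem 3.2.** *Let $\mathbb B\subset M$ be a Darboux ball. Let $\varphi=\varphi_0\varphi_1$, where $\varphi_0\in\mathrm{Ham}_c(\mathbb B)$ and $\varphi_1\in\mathrm{Ham}(M)$ is the identity on $\mathbb B$. Suppose we are given:*

- *a wall $Z\subset\mathbb B$ and an invariant open set $\Omega\Subset\mathbb B$ with $\partial\Omega\subset\mathrm{int}\,Z$;*
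- *a double cover of $\Omega$ to which $\varphi$ lifts;*
- *Whitney spheres $L,L'\subset\Omega$ over whose images the cover is trivial, where $L$ is non-resonant and its double point has action less than $\ell$.*

*Then there is $\delta>0$ such that every $\psi\in\mathrm{Ham}(M)$ with $d_H(\varphi,\psi)<\delta$ satisfies*
$$h_{\rm top}(\psi)\ge\limsup_{k\to\infty}\frac1k\log|I(\varphi^kL,L')|.$$

### 3.2. A model with almost maximal growth

Write $z=x+iy\in\mathbb C^n$ and fix a large $R$. Choose a smooth function $\vartheta\ge0$ that equals $1$ on $[0,R/5]$, decreases slowly to $0$, vanishes on $[2R/5,3R/5]$, and exceeds $r^2$ for $r\ge4R/5$. We ask that $\vartheta(r)-r^2$ have just two zeros, both simple. Let
$$f(z)=z_1^2+\dots+z_n^2-\vartheta(|z|).$$
Since $\mathrm{Re}\,f<0$ for $|z|\ge4R/5$, we can modify $f$ there, without creating zeros, so that $f=-1$ for $|z|\ge R$.

The zero set is regular and is given by $x\cdot y=0$ and $2|x|^2=|z|^2+\vartheta(|z|)$. It lies in $\{|x|\ge1\}$, and each of its components reaches $\{|z|>3R/5\}$.

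Let $\rho(z)=e^{i\pi\kappa(|z|)}z$, where $\kappa=1$ on $[0,2R/5]$ and $\kappa=0$ on $[R/2,\infty)$. This is the time-one map of a compactly supported autonomous Hamiltonian, and $f\circ\rho=e^{2\pi i\kappa}f$. So $\rho$ lifts to the branched cover $\{w^2=f(z)\}$ as $(z,w)\mapsto e^{i\pi\kappa}(z,w)$.

Over $|z|\le R/2$, this is the usual description of the Milnor fibre of a node and of its monodromy [Se, §4c]. The vanishing sphere $S$ is the preimage of the disc $\{y=0,\ |x|\le1\}$. By the Picard–Lefschetz formula, the lift acts on $n$-cycles by $c\mapsto c\pm(c\cdot S)S$. It sends $S$ to $\varsigma S$, where $\varsigma=(-1)^{n+1}$.

Now let $D$ be a diagonal matrix with entries at least $12R$. Let $y_1,\dots,y_m$ be the points of $3R\mathbb Z^n$ with $|D^{-1}y_a|\le1/4$. Then $m\ge2$ and $m\ge c_n\det D$, with $c_n>0$ depending only on $n$. Let $g$ be the product of the translates of $\rho$ centred at the points $iy_a$. Put
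$$\Xi(x,y)=(D^{-1}y,-Dx),\qquad g'=\Xi g\Xi^{-1},\qquad\varphi_D=g'gg'^{-1}g^{-1}.$$
The map $\Xi$ is symplectic, and $\Xi^2=-\mathrm{id}$ commutes with $g$.

**Proposition 3.3.** *Conjugate $\varphi_D$ by a sufficiently contracting homothety. After composition with an arbitrarily $C^\infty$-small element of $\mathrm{Ham}_c(\mathbb B)$, it satisfies the hypotheses on $\varphi_0$ in Theorem 3.2, with growth rate at least $4\log m$.*

*Proof. Step 1: Growth.* Let $f_D$ be the product of the $2m$ functions $f(z-iy_a)$ and $f(\Xi^{-1}z-iy_a)$. Those of the first family are constant outside disjoint balls in $\{|D^{-1}y|\le1/2\}$, and their zeros lie in $\{|x|\ge1\}$. For the second family the roles of $|x|$ and $|D^{-1}y|$ are exchanged. Hence each twist is supported away from the zeros of all other factors, and lifts to $\{w^2=f_D\}$ as above.

Let $S_a$ and $S_b'$ be the vanishing spheres of the two families. Spheres in the same family are disjoint. The discs below $S_a$ and $S_b'$ meet once, inside the convex set $\{|x|<1,\ |D^{-1}y|<1\}$, on which $f_D\ne0$. Orient all spheres using one sheet over this set. Then $S_a\cdot S'_b=\pm2$, with a sign independent of $a$ and $b$.

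The classes $\sum S_a$ and $\sum S'_b$ are independent, as their intersection matrix is non-singular. On their span, the lifts of $g$ and $g'$ act by
$$\begin{pmatrix}\varsigma&\pm2m\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\pm2m&\varsigma\end{pmatrix}.$$
The commutator has determinant $1$. Its trace is $16m^4+2$ if $\varsigma=1$, and $(4m^2\pm2)^2-2$ if $\varsigma=-1$. So it has an eigenvalue $\lambda\ge m^4$.

The eigenvector is not fixed by all the twists, so it pairs non-trivially with some vanishing sphere. Thus there are vanishing spheres $S,S'$ for which $\varphi_D^kS\cdot S'$ has upper growth rate at least $\log\lambda$.

*Step 2: The Lagrangians.* The standard Whitney sphere consists of the points $\gamma v$, where $v\in S^{n-1}$ and $\gamma$ runs along a loop from $0$ around $1$ in the right half-plane. It avoids $f^{-1}(0)$. Flattening the loop shows that its lift is homologous to the vanishing sphere, up to sign. So $S$ and $S'$ are represented by lifts of Whitney spheres $L$ and $L'$.

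By Hamiltonian isotopies in $\{f_D\neq0\}$, move their double points outside a ball containing all supports and zeros, each away from the other sphere. The cover may be non-trivial along the loop through a double point. In that case multiply $f_D$ by a function that equals $1$ outside a tiny ball about this point, near the point itself, and on one branch. On the other branch let it wind once around the unit circle in the radial direction.

This makes the cover trivial over the images of $L$ and $L'$. It adds zeros only in the tiny balls. Outside these balls the cover and the lifts are unchanged, so the numbers $I(\varphi_D^kL,L')$ are those of Step 1.

*Step 3: The wall.* Let $\Omega$ be a large open ball with the zeros of $f_D$ removed. A point near a zero of the first family stays outside the support of $g'$ under $g^{\pm1}$, and symmetrically for the second family. So $\varphi_D$ is the identity near $\partial\Omega$.

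Moreover, $\partial\Omega$ lies in a single component of $\mathrm{int}\,\mathrm{Fix}(\varphi_D)$. Indeed, one can follow a zero set of the first family out of the support of $g$, and then increase $|x|$. The second family is symmetric. Removing $L$, which has codimension $n\ge2$, leaves this component connected.

In the resulting open set, choose a compact connected neighbourhood $Z$ of $\partial\Omega$. Choose a function $\zeta\le1$, compactly supported in the same open set, that equals $1$ exactly on $Z$ and does so to infinite order.

Rescale everything into $\mathbb B$ so that the double point of $L$ has action less than $\ell$. Precompose $\varphi_D$ with the time-$c$ map of $\zeta$. Then $Z$ is a wall, and the intersection numbers do not change. The actions of the points of $L\cap\varphi_DL$, measured from that of $Z$, are all shifted by $\pm c$. By Sard's theorem these actions form a null set. Hence $L$ is non-resonant for almost every small $c$. ∎

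### 3.3. Approximation results and consequences

We need three results from $C^1$-dynamics.

**(D1)** [BCF] For generic $f\in\mathcal E(M)$, the entropy of $f$ is the supremum of the entropies of its horseshoes. Moreover, $f$ is a $C^1$-continuity point of $h_{\rm top}$.

**(D2)** [ABC] For generic $f$, the manifold $M$ is a homoclinic class, and any two hyperbolic periodic orbits are homoclinically related.

**(D3)** [SX] A map without dominated splitting is a $C^1$-limit of maps with a totally elliptic periodic point, that is, one with simple non-real eigenvalues of modulus one.

These results are stated for symplectomorphisms, and apply literally if $H^1(M;\mathbb R)=0$. Their proofs use only perturbations supported in disjoint Darboux balls. Such perturbations are Hamiltonian, so the results hold in $\mathrm{Ham}^1(M)$ in general.

We also use an elementary fact, proved by cutting off a generating function. A symplectic germ that fixes a point, with derivative near the identity, extends to a $C^1$-small Hamiltonian diffeomorphism with arbitrarily small support.

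**Proposition 3.4.** *Let $f\in\mathrm{Ham}^1(M)$ have a totally elliptic periodic point and a hyperbolic periodic orbit $O$. Let $\Delta$ be the sum of the positive Lyapunov exponents of $O$. For every $\epsilon>0$, every $C^1$-neighbourhood $\mathcal U$ of $f$ contains a smooth $\varphi$ with $\underline h(\varphi)\ge\Delta-\epsilon$.*

*Proof.* Here $C$ depends only on $n$. After small perturbations, $f$ is smooth and has a point $q$ with $f^j(q)=q$ and $Df^j(q)=\mathrm{id}$. Fix a Darboux chart at $q$. Choose $d$ so large that we remain well inside $\mathcal U$ when composing $f$ with any map that is supported in small disjoint balls of the chart and has derivative within $C/d$ of the identity.

By a much smaller perturbation and (D2), make $q$ hyperbolic and homoclinically related to $O$, with $f$ still smooth. A horseshoe containing both orbits has periodic orbits that spend almost all their time near $O$ and pass very close to $q$. So there are points $z_0$ of arbitrarily large minimal period $\tau$ with the following properties.

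- The points $z_i=f^{ij}(z_0)$, $0\le i\le3d$, lie in the chart, and $Df^j(z_i)$ is within $1/d$ of the identity.
- The matrix $E=Df^{\tau-3dj}(z_{3d})$ satisfies $\|\wedge^nE\|\ge e^{(\Delta-\epsilon/2)\tau}$.

Write $E=U_1\,\mathrm{diag}(D_0^{-1},D_0)\,U_2$, with $U_1,U_2$ unitary and $D_0\ge1$ diagonal. Then $\det D_0=\|\wedge^nE\|$. Put $D=12RD_0$ and $J(x,y)=(y,-x)$.

Perturb $f$ near the points $z_i$ so that the transitions between them become affine. The transition from $z_{3d}$ to $z_0$ keeps the linear part $E$. Choose the other linear parts so that the first, second and third groups of $d$ steps have the products
$$U_1^{-1},\qquad\mathrm{id},\qquad U_2^{-1}\,\mathrm{diag}\big((12R)^{-1},12R\big)\,J,$$
with every step of the second group a translation. These matrices range over a fixed compact set, so each step can be taken within $C/d$ of the identity. The return map near $z_d$ is now $\Xi$.

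Since $\Xi^2=-\mathrm{id}$, there is a ball $\mathbb B$ near $z_d$ on which $f^{4\tau}=\mathrm{id}$ and whose first $4\tau$ iterates are disjoint. It passes through the second group of steps four times. During these passages insert tiny rescaled copies of $g^{-1},g^{-1},g,g$, centred on the orbit of the centre of $\mathbb B$. Split each copy into $d$ equal pieces of its flow. Rescaling does not change derivatives, so the resulting map $\varphi$ lies in $\mathcal U$. On $\mathbb B$, in rescaled coordinates,
$$\varphi^{4\tau}=\Xi g\,\Xi g\,\Xi g^{-1}\,\Xi g^{-1}=\varphi_D.$$

Finally, precompose $\varphi$ with the small map from Proposition 3.3. We have $d_H(\varphi^{4\tau},\psi^{4\tau})\le4\tau\,d_H(\varphi,\psi)$. So Theorem 3.2, applied to $\varphi^{4\tau}$, gives
$$\underline h(\varphi)\ge\frac{\log m}{\tau}\ge\Delta-\frac\epsilon2-\frac C\tau.$$
Taking $\tau$ large completes the proof. ∎

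*Proof of Theorem 1 and Corollary 1.* The function $\underline h$ is lower semi-continuous for $d_H$, hence for the $C^1$-topology. It is therefore $C^1$-continuous at generic points. Let $f\in\mathcal E(M)$ be such a point that also satisfies (D1) and (D2). By (D2), $h_{\rm top}(f)>0$.

Take a horseshoe with entropy close to $h_{\rm top}(f)$. Ruelle's inequality bounds this entropy by the average of the logarithm of the unstable Jacobian for the measure of maximal entropy. That measure is a limit of periodic measures. So the horseshoe contains a periodic orbit with $\Delta>h_{\rm top}(f)-\epsilon$.

This orbit persists under the perturbation in (D3). Proposition 3.4 then gives maps arbitrarily close to $f$ with $\underline h>h_{\rm top}(f)-2\epsilon$. By continuity, $\underline h(f)\ge h_{\rm top}(f)$. The reverse inequality holds because $f$ is a $C^1$-limit of smooth maps and a continuity point of $h_{\rm top}$.

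Both functions are continuous at $f$, so the inequality of Corollary 1 holds on a neighbourhood of $f$. The union of these neighbourhoods is open and dense. ∎

## 4. Proof of the stability result (Theorem 3.2)

### 4.1. Reduction to Euclidean space

**Theorem 4.1.** *Let $\varphi\in\mathrm{Ham}_c(\mathbb R^{2N})$ have a wall $Z$. Let $\Sigma$ be closed, $\Omega$ bounded and open, and $\Omega_0\subset\Omega$ compact. Suppose that these three sets are invariant and that*
$$\Sigma\cap(\Omega\setminus\Omega_0)\subset\mathrm{int}\,Z.$$
*Suppose that $\varphi$ lifts to a double cover of $\Omega$. Let $L,L'\subset\mathrm{int}\,\Omega_0$ have quantizations in $\mathcal T_\ell$ and $\mathcal T$ respectively. Assume that the cover is trivial over their images and that $L$ is non-resonant.*

*Then there are $\delta,c>0$ with the following property. If $\psi\varphi^{-1}$ has a compactly supported Hamiltonian bounded by $\delta$, and $\psi^kL\subset\Sigma$ for all $k\ge0$, then*
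$$\mathrm{vol}(\psi^kL)\ge c\,|I(\varphi^kL,L')|\qquad\text{for all }k\ge0.$$

*Proof of Theorem 3.2 from Theorem 4.1.*

*Step 1: An embedding.* Let $\pi:P\to M$ be the fibre product of a prequantization bundle and the unitary frame bundle. Its group is $\Gamma=S^1\times U(n)$. Choose a connection $\varpi$ whose circle component satisfies $\ell\,d\varpi_0=\pi^*\omega$.

Let $Y$ be the product of $P$ with a small ball in $\mathrm{Lie}(\Gamma)^*$, with coordinate $\zeta$. The form $\lambda=\ell\varpi_0+\langle\zeta,\varpi\rangle$ makes $Y$ exact symplectic, with symplectically trivial tangent bundle. The submanifold $P$ is coisotropic, with reduction $M$.

Embed $Y$ in $\mathbb R^N$ and extend $\lambda$ to a section of $T^*\mathbb R^N|_Y$. This gives an exact symplectic embedding $Y\to\mathbb R^{2N}$. Its normal bundle is stably trivial, and hence trivial for large $N$. So a neighbourhood of $Y$ is the product of $Y$ with a small ball in $\mathbb C^m$, where $m$ is as large as we wish.

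By the coisotropic neighbourhood theorem, a neighbourhood of $\pi^{-1}\mathbb B$ is $\mathbb B\times V$, where $V$ is a neighbourhood of $\Gamma\times\{0\}$ in $T^*\Gamma\times\mathbb C^m$. Here and below we shrink $\mathbb B$ slightly when needed.

*Step 2: Lifting the maps.* Pull a Hamiltonian on $M$ back to the neighbourhood of $Y$, and cut it off away from $P$. This does not increase its supremum norm. Near $P$, its flow fixes the $\mathbb C^m$-coordinate. The flow preserves $P$ and covers the original flow there.

The lift of $\varphi_1$ acts on $\pi^{-1}\mathbb B$ by a gauge transformation, which is isotopic to the identity. By the parametric coisotropic neighbourhood theorem, its germ there is isotopic to the identity through symplectic germs preserving each fibre. This isotopy has a Hamiltonian that vanishes on $P$ and is independent of the $\mathbb C^m$-coordinate. Cutting it off, we correct the lift to be the identity on $\mathbb B\times V$, after shrinking $V$.

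Lift $\varphi_0$ using the product structure. We obtain a map $\hat\varphi$ equal to $\varphi_0\times\mathrm{id}$ near $\mathbb B\times Z'$, where $Z'\subset V$ is a compact connected neighbourhood of $\Gamma\times\{0\}$. Compose it with the flow of a suitably cut-off function on $V$ that vanishes on $Z'$ and has, just outside $Z'$, the sign of the Hamiltonian of the wall. Then $Z\times Z'$ is a wall of $\hat\varphi$.

For $\psi=\theta\varphi$, define $\hat\psi=\hat\theta\hat\varphi$, where $\hat\theta$ is the lift of a small Hamiltonian generating $\theta$.

*Step 3: Lifting the data.* Let $W\subset\mathbb C^m$ be a tiny Whitney sphere, and put $L_V=\Gamma\times W$. Let $L_V'\subset\mathrm{int}\,Z'$ be a tiny Whitney sphere meeting $L_V$ transversely in two points. A small neighbourhood $\Omega_V$ of $L_V\cup L_V'$ has a double cover that is trivial over each of them, with sheets agreeing at exactly one of the two points. Set
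$$\hat L=L\times L_V,\qquad\hat L'=L'\times L_V',\qquad\Sigma=P\times W,\qquad\hat\Omega=\Omega\times\Omega_V.$$

Give $\hat\Omega$ the product of the two covers, in the sense of $\mathbb Z/2$-bundles. Then $I(\hat\varphi^k\hat L,\hat L')=\pm2I(\varphi^kL,L')$. For the compact set, take the product of $\Omega$ minus a thin neighbourhood of $\partial\Omega$ with a compact neighbourhood of $L_V\cup L'_V$ in $\Omega_V$. The required inclusion in the wall follows.

The actions of $\hat L\cap\hat\varphi\hat L$ differ from those of $L\cap\varphi L$, modulo $\ell$, by at most the action of the double point of $W$. So $\hat L$ is non-resonant if $W$ is small.

*Step 4: Quantizations.* The Lagrangian $\hat L'$ is a Hamiltonian image of a product of two Whitney spheres of different sizes. It is quantized by an external product and (S1).

For $\hat L$, shrinking $L\times W$ by homotheties gives a Legendrian isotopy in $\mathbb R^{2N}\times\mathbb R/\ell\mathbb Z$, because all its double points have non-zero action of absolute value less than $\ell$. So we may assume that $\hat L$ is very close to a fibre $\Gamma$.

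This fibre is isotropic, has periods in $\ell\mathbb Z$, and projects to an embedded submanifold of $\mathbb R^N$ with trivial normal bundle. Translating $t$ by an $\mathbb R/\ell\mathbb Z$-valued function on a tubular neighbourhood, we may assume that it lies in the zero section. Up to isotopy, our chart $T^*\Gamma\times\mathbb C^{n+m}$ then differs from the standard chart by a map $\Gamma\to U(n+m)$. For large $m$ this map can be deformed into $U(m)$. It thus suffices to quantize the family of spheres $\gamma W$, $\gamma\in U(m)$.

The quantization of a Whitney sphere is unique up to shift, and its derived endomorphisms are $\mathbb F$. So the local families given by [GKS] glue over the universal cover of $U(m)$. A deck transformation acts by the shift given by its Maslov index, which is even. The family therefore descends with coefficients $\mathbb F[u^{\pm1}]$.

*Step 5: Entropy.* We have $\hat\psi^k\hat L=\pi^{-1}(\psi^kL)\times W\subset\Sigma$. Its volume is at most a fixed multiple of $\mathrm{vol}(\psi^kL)$. By Yomdin's theorem [Y], the exponential growth rate of the latter is at most $h_{\rm top}(\psi)$. Theorem 4.1 now gives the result. ∎

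The rest of this section proves Theorem 4.1. Let $F$ quantize $L$, and put $F_k=K_\psi^kF$.

### 4.2. Confinement by the wall

By partial Fourier transform, $K_\varphi$ is $\mathrm{Op}$ of a sheaf that is simple along the Legendrian lift of the graph of $\varphi$. Near $Z$ this graph has a generating function $\Theta(x,p)$. By the Hamilton–Jacobi equation, $\Theta$ vanishes on $Z$ and has a constant non-zero sign nearby. We assume $\Theta\ge0$. Otherwise, use the inverses of $K_\varphi$ and $K_\psi$ in the definitions of $K$ and $K'$ below.

Simple sheaves along the same Legendrian are locally microlocally isomorphic up to shift, and over $\mathbb F_2$ the isomorphism is unique. Let $K=\mathrm{Op}(\sigma)$ be the translate and shift of $K_\varphi$ for which $\sigma$ is microlocally isomorphic to $\mathbb F_{\{t\ge\Theta\}}$ near $Z$. Let $K'$ be the same translate and shift of $K_\psi$.

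**Lemma 4.2.** *For all small $b>0$ there is a morphism $\bar e:B_b\to\sigma*B_b$ whose cone $\nu$ has no outputs in $\mathrm{int}\,Z$.*

*Proof.* Consider $\mathcal V=R\Gamma_{\{t\ge0\}}(\sigma)|_{t=0}$. It depends only on the microlocal behaviour of $\sigma$ at the covectors $dt$. Near $Z$ it therefore agrees with the corresponding complex for $\mathbb F_{\{t\ge\Theta\}}$, which is supported on $Z$.

The restriction $\mathbf 1\to\mathbb F_{\{t\ge\Theta\}}$ gives a section of $\mathcal V$ near $Z$, which we extend by zero. Since $\sigma$ is independent of $(x,p)$ at infinity,
$$H^0(\mathbb R^{2N};\mathcal V)=\varinjlim_{b\to0}\mathrm{Hom}(\mathbb F_{\{0\le t<b\}},\sigma)=\varinjlim_{b\to0}\mathrm{Hom}(\mathbf 1,\sigma*B_b).$$
So the section comes from a morphism $e:\mathbf 1\to\sigma*B_b$. It is a microlocal isomorphism at $(w;0;0)$ for every $w\in\mathrm{int}\,Z$. Extend it to $\bar e$ using the product of $B_b$.

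Let $\partial:B_b\to T_{-b}B_b[1]$ be the connecting map of $B_{2b}\to B_b$. After halving $b$, the morphism $e$ lifts to $B_{2b}$, so $\partial e=0$. Since $\partial$ is a derivation of the Koszul algebra, $\partial\bar e=\bar e\partial$.

At $(w;0;-b)$, the map $\partial$ is a microlocal isomorphism on both source and target, because neither $B_{2b}$ nor $\sigma*B_{2b}$ has microsupport there. Hence $\bar e$ is a microlocal isomorphism at $(w;0;-b)$ too. As $\varphi$ fixes $Z$, these two are the only points of $ss(B_b)\cup ss(\sigma*B_b)$ with output $w$. ∎

By non-resonance and (S2), we can fix $b$ so small that also
$$\mathrm{Hom}^*(F,T_aKF*B_b)=0\qquad\text{for }0\le a\le b.\tag{4.1}$$

**Proposition 4.3.** *Suppose $C\delta<b$. Let $\theta\in\mathrm{Ham}_c(\mathbb R^{2N})$, and let $\nu'$ be a symbol with all inputs in $\theta(\Omega\setminus\Omega_0)$. Then $Y=\mathrm{Op}(\nu')K_\theta F_k$ is $C\delta$-torsion for every $k\ge0$.*

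*Proof.* The kernel $K'$ is $C\delta$-close to $K$ and commutes with $K_\psi$. Hence
$$\mathrm{Hom}^*(F_k,T_aK'F_k*B_b)\cong\mathrm{Hom}^*(F,T_aK'F*B_b).$$
By (4.1), it follows that $\tau_{C\delta}$ kills the morphism $e:F_k\to KF_k*B_b$, with $C$ independent of $k$.

Since $|F_k|\subset\Sigma$ and $\Sigma$ is invariant, Lemmas 2.1 and 4.2 give $|\mathrm{Op}(\nu)F_k|\subset\Sigma\setminus\mathrm{int}\,Z$. This set is disjoint from $\Omega\setminus\Omega_0$. So the functor $\mathrm{Op}(\nu')K_\theta$ kills $\mathrm{Op}(\nu)F_k$ and turns $\bar e$ into an isomorphism.

It follows that $\tau_\epsilon$ kills the unit $Y\to Y*B_b$, where $\epsilon=C\delta$. Thus $\tau_\epsilon=\tau_b\circ j$ on $Y$, for some $j:Y\to T_{\epsilon-b}Y$. Iterating gives $\tau_\epsilon=\tau_{\epsilon+i(b-\epsilon)}\circ j^i$ for all $i$. The right-hand side vanishes for large $i$, because $Y$ is tame. ∎

### 4.3. An index for approximate idempotents

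Let $\Lambda$ be the Novikov field, with valuation $v$. Extend $v$ to $\Lambda(q)$ by $v(\sum a_iq^i)=\min v(a_i)$. A non-zero element of $\Lambda(q)$ has a leading coefficient in $\mathbb F(q)$, and we denote the degree of that coefficient by $\deg$. This defines a homomorphism to $\mathbb Z$. It vanishes on $\Lambda^\times$, and on $1+x$ whenever $v(x)>0$.

Let $A,\epsilon>0$, with $A/\epsilon$ larger than a suitable absolute constant. A matrix is *bounded* if its entries have valuation at least $-C\epsilon$. It is *negligible* if they have valuation at least $A-C\epsilon$. We write $\equiv$ for equality modulo negligible matrices. Since $v$ is non-archimedean, the sizes of the matrices do not affect any estimate.

In this subsection, complexes are $\mathbb Z/2$-graded, finite-dimensional and based. Differentials, chain maps and homotopies are bounded matrices that satisfy the usual identities up to $\equiv$.

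**Lemma 4.4.** *Let $X$ be a chain endomorphism of a complex over $\Lambda$, with $X^2$ homotopic to $X$. There is an integer $\mathrm{ind}\,X$ with the following properties.*

1. *It is invariant under homotopy and under conjugation by homotopy equivalences over $\Lambda$.*
2. *Its absolute value is at most $C$ times the rank of the complex.*
3. *Suppose $v(X)\ge0$ and $X$ reduces to a projection $\Pi$ modulo the maximal ideal. Then $\mathrm{ind}\,X=\pm(\mathrm{rk}\,\Pi_{\rm even}-\mathrm{rk}\,\Pi_{\rm odd})$.*

*Proof.* Consider first a complex over $\Lambda(q)$ with differential $D$ and a contraction $\kappa$. Replacing $\kappa$ by $\kappa D\kappa$, we may assume $\kappa^2\equiv0$. Then $(D+\kappa)^2\equiv1$. Define the *torsion* as $\deg\det(D+\kappa)$, with the map taken from the even to the odd part. Negligible changes do not affect it.

If $\kappa'$ is another such contraction, put $g=D\kappa+\kappa'D$. Then
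$$g(D+\kappa)\equiv(D+\kappa')g,\qquad(g-1)^2\equiv0.$$
So the eigenvalues of $g-1$ have positive valuation, and $\deg\det g=0$ in each parity. Hence the torsion does not depend on $\kappa$.

Bounded unipotent changes of basis do not affect the torsion either. Such a change splits a triangular extension of two contractible complexes, so the torsion is additive on these extensions.

Define the torsion of a homotopy equivalence to be that of its cone. Homotopic maps have cones that differ by a unipotent change of basis. For composable equivalences $f,f'$, join their cones by the identity of the common complex. An elementary change of basis turns the result into an extension of the cones of $f'f$ and of the identity. So torsion is additive under composition.

Now $1+(q-1)X$ has the homotopy inverse $1+(q^{-1}-1)X$. Let $\mathrm{ind}\,X$ be its torsion. Property 1 follows from the previous paragraph. For property 2, the contraction of the cone is a universal polynomial in the given maps and homotopies. So the entries of $D+\kappa$ are Laurent polynomials in $q$ with exponents bounded by $C$.

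In case 3, the matrix $1+(q-1)X$ has a bounded inverse. Its torsion is then the difference of the values of $\deg\det$ in the two parities. These values are the ranks of $\Pi$. ∎

### 4.4. Markings

Let $\mathcal A$ be the direct image of the constant sheaf under the double cover. It is a sheaf of algebras, locally isomorphic to $\mathbb F\times\mathbb F$. Because the characteristic is $2$, there is an exact sequence
$$0\to\mathbb F\to\mathcal A\to\mathbb F\to0.\tag{4.2}$$

**Choices.** Let $\varphi_s$, $s\in[0,1]$, be a compactly supported Hamiltonian isotopy from the identity to $\varphi$. A pair $(\chi,\chi')$ of functions with values in $[0,1]$ is *admissible at $s$* if

- $\chi'=1$ near $\varphi_s(\Omega_0)$;
- $\chi=1$ near $\mathrm{supp}\,\chi'$;
- $\mathrm{supp}\,\chi\subset\varphi_s(\Omega)$.

This condition is open in $s$. Divide $[0,1]$ into finitely many closed intervals, each with one admissible pair. At each endpoint choose a further admissible pair that is smaller than the two adjacent ones. Here we identify $s=1$ with $s=0$, using the lift of $\varphi$. Within an interval, the local systems $(\varphi_s)_*\mathcal A$ are canonically identified near $\mathrm{supp}\,\chi$, and we denote them by $\mathcal A$.

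For each function $\chi$ in this finite list, choose $\chi^{\rm out}$ with values in $[0,1]$ that vanishes near $\mathrm{supp}\,\chi$. We ask that $1-\chi^{\rm out}$ be supported in $\varphi_s(\Omega)$ for the relevant $s$.

Now fix $A>0$ so small that the following conditions hold.

- The Legendrian lifts of $L$ and $L'$ have no Reeb chords of length at most $3A$.
- Lemma 2.2 applies to every pair $(A\chi,A\chi')$.
- The cones of $Q_A\to Q_{A\chi}$ have no inputs or outputs in $\varphi_s(\Omega_0)$.
- The cones of $Q_A\to Q_{A\chi}\oplus Q_{A\chi^{\rm out}}$, and of the restrictions between listed functions, have all inputs and outputs in $\varphi_s(\Omega\setminus\Omega_0)$.

These choices depend neither on $\psi$ nor on $k$. We take $\delta$ much smaller than $A$ and $b$.

Let $G$ quantize a small translate of $L'$. A *state* consists of a parameter $s$, one of the pairs chosen for $s$, and objects
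$$E=K_{\varphi_s}F_j,\qquad H=GK_\varphi^iK_{\varphi_s}^{-1}\qquad(i,j\ge0).$$
For a state, abbreviate $Q=Q_{A\chi}(\mathcal A)$, $Q'=Q_{A\chi'}(\mathcal A)$ and $B=B_A$. The product of $\mathcal A$ gives $\mu:QQ\to Q'$. Since $|H|\subset\varphi_s(\Omega_0)$, Lemma 2.1 gives $HQ_{A\chi}\cong HQ_{A\chi'}\cong H*B$.

**Definition 4.5.** A *marking of loss $\epsilon$* is a pair of morphisms of loss $\epsilon$,
$$\alpha:E\to QE,\qquad\beta:HQ'\to H*B,$$
that satisfy the following identities after the loss is raised to $3\epsilon$:
$$\mu\circ(Q\alpha)\circ\alpha=r\circ\alpha,\qquad\mu\circ(\bar\beta*B)\circ(\bar\beta Q)=\beta\circ(H\mu).\tag{4.3}$$
Here $\bar\beta=\beta\circ(Hr)$, and translation functors are omitted.

One should think of $\alpha$ as the indicator function of a sheet over $E$, and of $\beta$ as evaluation on a sheet over $H$. A marking defines
$$X=(\bar\beta E)\circ(H\alpha):HE\to HE*B.$$
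The interchange law and (4.3) give $X^2=X$ after raising the loss. Suppose that the underlying Lagrangians are transverse. Then the matrix of $X$, divided by $T^{2\epsilon}$, satisfies the hypothesis of Lemma 4.4. We call its index the *index of the marking*.

The next lemma prevents losses from accumulating.

**Lemma 4.6.** *There is $\eta=C\delta$ with the following property. Let $\eta\le\epsilon\le A/20$. For any marking of loss $\epsilon$ of any state, there is a marking of loss $\eta$ that agrees with it after both are raised to loss $\epsilon+\eta$.*

*Proof.* Call a pair of objects $(Y,Y')$ *$\eta$-quiet* if $\tau_\eta$ kills
$$\mathrm{Hom}^*\big(Y,\mathrm{Cone}(T_aY'\to T_{a'}Y')\big)\qquad\text{for }0\le a\le a'\le A/2-\eta.$$
Quietness passes to direct summands. It passes to cones in either variable, with the constants added. It holds whenever $Y'$ is $\eta$-torsion.

Hamiltonian diffeomorphisms preserve the lengths of Reeb chords. So $(E,E*B)$ is $0$-quiet by (S2). By Proposition 4.3, the cone of
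$$E*B\to Q_{A\chi}E\oplus Q_{A\chi^{\rm out}}E$$
is $C\delta$-torsion. Hence $(E,Q_{A\chi}E)$ is $C\delta$-quiet. By (4.2), so is $(E,QE)$, and likewise $(E,Q'E)$.

The objects $HQ'$ and $HQQ$ are iterated cones of $H$, $T_{-A}H$ and $T_{-2A}H$. By (S2), the pairs $(HQ',H*B)$ and $(HQQ,H*B)$ are $0$-quiet.

For an $\eta$-quiet pair, the long exact sequence has two consequences in the stated range. A morphism of loss $\epsilon$, once raised by $\eta$, comes from a morphism of loss $\eta$. A morphism that vanishes at some higher loss vanishes already when raised by $\eta$.

The first consequence provides the new $\alpha$ and $\beta$. Their defects in (4.3) have loss $2\eta$ and vanish at loss $3\epsilon+2\eta$. By the second consequence, they vanish at loss $3\eta$. ∎

**Lemma 4.7.** *Suppose that $\varphi^kL$ and $|G|$ are transverse, and that their intersection points have distinct actions modulo $\ell$. Then the state with $s=0$, $E=F$ and $H=GK_\varphi^k$ has a marking of loss $0$ and index $\pm I(\varphi^kL,L')$.*

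*Proof.* Choose sheets of the cover near $L$ and near $|H|$. The first gives a multiplicative map $\mathbb F\to\mathcal A$, by its indicator function. The second gives a multiplicative map $\mathcal A\to\mathbb F$, by evaluation.

Choose nested pairs of cut-off functions $(\chi_1,\chi_1')$ and $(\chi_2,\chi_2')$, equal to $1$ near $L$ and near $|H|$ respectively. Take them supported where $\chi'=1$ and where the corresponding sheet is defined. Let $a>0$ be very small. It may depend on $k$.

By (S2), the map $\mathrm{Hom}^*(F,F*B)\to\mathrm{Hom}^*(F,F*B_a)$ is bijective. By (4.2) and the five lemma, so is
$$\mathrm{Hom}^*(F,QF)\to\mathrm{Hom}^*(F,Q_{a\chi_1}(\mathcal A)F),$$
and similarly for $Q'$ and $\chi_1'$. Define $\alpha$ as the preimage of $F\to Q_{a\chi_1}F\to Q_{a\chi_1}(\mathcal A)F$.

Again by (S2), morphisms from $HQ'$ or $HQQ$ to $H*B$ correspond bijectively to their reductions to $H*B_a$. Define $\beta$ by its reduction
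$$HQ'\to HQ_{a\chi_2'}(\mathcal A)\to HQ_{a\chi_2'}\cong H*B_a.$$
The identities (4.3) can be checked after these reductions, where they follow from Lemma 2.2.

For each $z\in L\cap|H|$, choose $\chi_z\le\chi_1,\chi_2$ equal to $1$ near $z$, with supports in small disjoint balls. For small $a$, Lemma 2.1 and (S3) give
$$HF*B_a\cong\bigoplus_zHQ_{a\chi_z}F.$$
Under this isomorphism, the reduction of $X$ is the unit followed by the projection onto the summands at which the two sheets agree. The summand of $z$ carries the microstalk at the action of $z$.

So $X$ reduces, modulo the maximal ideal, to the projection onto the generators at which the sheets agree. By Lemma 4.4(3) and (S3), its index is, up to sign, the signed count of these points. This count is $\pm I(\varphi^kL,L')$. ∎

### 4.5. Conclusions

*Proof of Theorem 4.1.* Fix $k$, and let $G$ quantize $L'+v$, where $v$ lies in a small ball independent of $k$. For almost every $v$, this translate is transverse to $\varphi^{k-j}\psi^jL$ for all $0\le j\le k$.

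The hypothesis of Lemma 4.7 also holds for almost every $v$. Indeed, generic intersections avoid the double loci, and the difference of the actions at two distinct points $z,z'$ has non-zero derivative $\pm\omega(\,\cdot\,,z-z')$ in $v$.

We connect the state $(F,GK_\varphi^k)$ to the state $(F_k,G)$ in $k$ rounds. A round starts at $(F_j,GK_\varphi^{k-j})$ and lets $s$ run from $0$ to $1$, arriving at $(K_\varphi F_j,GK_\varphi^{k-j-1})$. It then replaces $K_\varphi F_j$ by $F_{j+1}$. All these states have transverse Lagrangians. The whole path splits into finitely many moves of two kinds.

*First kind: $E$ and $H$ are replaced by $C\delta$-close objects, with the cut-off functions fixed.* By (S1), this covers small steps in $s$ and the last step of a round. Conjugate the marking by the morphisms that realize the closeness. This gives a marking whose loss is larger by at most $C\delta$. The two endomorphisms $X$ are conjugate up to homotopy, so the index is unchanged.

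*Second kind: the cut-off pair is replaced by a smaller or a larger one.* The restriction $r$ induces isomorphisms on $HQ$, $HQ'$ and $HQQ$, so $\beta$ transfers. On $QE$ and $Q'E$ its cones are $C\delta$-torsion, by Proposition 4.3. So $\alpha$ and its identity in (4.3) transfer in either direction, with additional loss at most $C\delta$. After raising the loss, $X$ is unchanged.

After each move, Lemma 4.6 brings the loss back to $\eta$ without changing the index. Thus every marking along the path has loss at most $C\delta$, however many moves are made. Lemma 4.4 applies to each move once $\delta/A$ is smaller than an absolute constant.

Starting from the marking of Lemma 4.7, we obtain a marking of $(F_k,G)$ with index $\pm I(\varphi^kL,L')$. By Lemma 4.4(2),
$$|I(\varphi^kL,L')|\le C\,\#\big(\psi^kL\cap(L'+v)\big).$$
Integrate over $v$. By the area formula, the integral of the number of intersections is at most $\mathrm{vol}(\psi^kL)\,\mathrm{vol}(L')$. This proves the theorem. ∎

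## 5. Projective spaces and four-manifolds

*Proof of Corollary 2.* We show that no element of $\mathrm{Ham}^1(M)$ has a dominated splitting. By [BV], such a splitting gives a decomposition $TM=E^u\oplus E^c\oplus E^s$. Here $V=E^u\oplus E^s$ is a non-zero symplectic subbundle, and $E^u$ is Lagrangian in $V$. In particular, $c_1(V)$ vanishes rationally.

On $\mathbb{CP}^n$, the product of the Chern polynomials of $V$ and its complement has degree at most $n$. It therefore equals
$$(1+x)^{n+1}-x^{n+1}=\prod_{\zeta^{n+1}=1,\ \zeta\ne1}\big(1+(1-\zeta)x\big).$$
So $c_1(V)/x$ is a non-empty sum of numbers $1-\zeta$. Each has positive real part, which is a contradiction.

In dimension four, a non-zero Euler characteristic excludes a line field. So $E^u$ has rank two, and the map is Anosov. Lift the map, which is homotopic to the identity, to a cover on which $E^u$ is orientable. For each iterate, all fixed points then have the same index. By the Lefschetz formula their number is bounded independently of the iterate. This contradicts the density of periodic points of a volume-preserving Anosov map. ∎
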